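# Exponential convergence in space and time for the Navier–Stokes equations in polygons and polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider unsteady incompressible flow with no-slip walls in a Lipschitz polygon or polyhedron, possibly curved and nonconvex. The data are piecewise analytic. They need not be small, and no higher compatibility conditions are imposed. We prove that every strong solution has weighted analytic regularity jointly in space and time. We then prove that a fully discrete $hp$ method with $N$ unknowns has error $O(\exp(-bN^{1/(2d+2)}))$, up to the initial time. For $d=2$ this holds on every finite time interval. For $d=3$ it holds as long as the solution is strong. We also prove weighted analytic regularity and exponential approximability for every steady weak solution in a polyhedron.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\in\{2,3\}$, and $\nu>0$. Consider

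$$\partial_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla\pi=f,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0. \tag{1}$$

Even for $u_0=0$ and polynomial $f$, the solution is in general singular at corners and edges, and it has a boundary layer of width $\sqrt{\nu t}$. The problem solved here is whether (1) can nevertheless be discretized with exponential convergence.

### Previous results

*Steady flow.* Marcati and Schwab [MS] proved weighted analytic regularity in plane polygons for small data, and named polyhedra as a further problem. Schötzau, Marcati and Schwab [SMS] deduced exponential $hp$ convergence. Mixed boundary conditions [HMS] and exponential $n$-width bounds [RPSRS] followed. All these results are steady, two-dimensional and for small data.

*Unsteady flow.* The known rates with no-slip walls are algebraic. Heywood and Rannacher [HR] showed that smoothness up to $t=0$ requires nonlocal compatibility conditions, and proved fixed-order estimates without them. Chrysafinos and Walkington [CW] obtain any fixed order for smooth solutions. Li, Rao, Zhang and Zhou [LRZZ] obtain essentially second order for $L^2$ data in convex polygons.

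*Linear problems.* Exponential convergence of $hp$ time stepping is due to Schötzau and Schwab [SS]. Perugia, Schwab and Zank [PSZ] prove it for a space-time formulation of fractional order in time, with an algebraic rate in space. Melenk and Rieder [MR] obtain exponential rates in space and time for scalar equations on intervals and smooth plane domains. Scalar boundary layers in polygons are treated in [BMS]. In three dimensions there are results for linear elliptic problems [CDN, SSW] and for the fractional Laplacian on a cube [BFMMS].

### What is new

To my knowledge, Theorems 1 and 2 give the first space-time weighted analytic regularity and the first exponential error bound for (1) in domains with corners, in either dimension. Theorem 3 gives the first such results for steady Navier–Stokes flow in polyhedra.

### The idea

We start from two ingredients of [PSZ]: weighted analyticity in time, resolved by a geometric $hp$ mesh, and a formulation in which the time derivative is shared between trial and test functions.

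Weighted analyticity in time means that $s\mapsto u(e^st)$ is analytic. We enlarge this dilation group by piecewise projective dilations of $\Omega$, one for each vertex of a triangulation. A single application of the implicit function theorem then controls the initial, face, edge and corner singularities together.

The fractional formulation is what makes this work. A spatial deformation puts an operator in front of $\partial_t$ that is bounded on $L^2$, but in general not on the dual of the energy space. Such a perturbation is unbounded in the usual parabolic spaces and bounded in the fractional ones.

Fractional formulations also appear in [SZ, ScSt]. Proving analyticity by inserting parameters goes back to [AC, Ma, An]. Analytic dependence of steady flows on the domain is proved in [CSZ].

## 2. Results

### Geometry

Let $\Omega$ be a bounded Lipschitz domain. Assume $\overline\Omega=F(\widehat\Omega)$, where $\widehat\Omega$ is a closed polygon or polyhedron with a fixed conforming triangulation, and $F$ is bi-Lipschitz and analytic on each closed simplex. For straight sides take $F=\mathrm{id}$. We transport the simplices $K$ and the hat functions $\lambda_a$ of the vertices $a$ to $\overline\Omega$.

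For a real vector $\zeta=(\zeta_a)$ define $\Phi_\zeta:\overline\Omega\to\overline\Omega$ by

$$\lambda_a\circ\Phi_\zeta=\frac{e^{\zeta_a}\lambda_a}{\sum_{a'}e^{\zeta_{a'}}\lambda_{a'}}.$$

These maps form a group of bi-Lipschitz homeomorphisms preserving every simplex and every face. On each closed simplex, $\Phi_\zeta(x)$ is analytic in $(\zeta,x)$.

If $K$ has vertices $a,a_1,\dots,a_d$, the coordinates $y_i=\lambda_{a_i}/\lambda_a$ identify its interior with $(0,\infty)^d$. In these coordinates $\Phi_\zeta$ is the dilation

$$y_i\mapsto e^{\zeta_{a_i}-\zeta_a}y_i. \tag{2}$$

The *patch* $Q=Q(K,a)$ is the set $y\in[0,1]^d$, on which the coordinates are bi-Lipschitz. The patches form a conforming quadrilateral or hexahedral mesh. The nonzero coordinates of a point $x$, together with one extra $1$, are the nonzero numbers $\lambda_{a'}(x)/\max_a\lambda_a(x)$. Hence:

**(G)** A point has the same coordinates, up to order, in every patch that contains it.

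Faces $\{y_i=1\}$ separate patches of one simplex. Faces $\{y_i=0\}$ lie in faces of the triangulation.

### Data and regularity

We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2(\Omega)$ product and norm, and give $H^1_0$ the norm $|v|_1=\|\nabla v\|$. Let $V=\{v\in H_0^1(\Omega)^d:\operatorname{div}v=0\}$ and let $H$ be its closure in $L^2$. A Banach-valued function of real parameters is called *analytic* if it extends holomorphically to a complex neighbourhood of $0$.

Fix $0<T<T_*$ and assume:

**(D)** The force $f$ is analytic on $[0,T_*]\times K$ for each closed simplex $K$. Moreover $u_0\in V$, and $\zeta\mapsto u_0\circ\Phi_\zeta\in H_0^1$ is analytic.

**(S)** Problem (1) has a strong solution, that is, a weak solution $u\in L^\infty(0,T_*;V)$.

Condition (D) admits every $u_0\in V$ that is analytic on each closed simplex, such as $u_0=0$. It also admits the steady flows of Theorem 3. Condition (S) is automatic for $d=2$, and holds for small $T_*$ if $d=3$ (Lemma 4). Constants may depend on the geometry, $\nu$, $T$, $T_*$, the data and the solution.

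**Theorem 1.** *Assume (D) and (S). There are $C,\rho>0$ such that, for every $t\in(0,T]$, the map*

$$(s,\zeta)\mapsto u(e^st)\circ\Phi_\zeta\in H_0^1$$

*extends holomorphically to the polydisc of radius $\rho$ and is bounded there by $Ct^{-1/4}$. In particular, on every patch and for all $k$ and $\alpha$,*

$$\|(t\partial_t)^k(y_1\partial_{y_1})^{\alpha_1}\cdots(y_d\partial_{y_d})^{\alpha_d}u(t)\|_{H^1((0,1)^d)}\le Ct^{-1/4}\rho^{-k-|\alpha|}\,k!\,\alpha!.$$

### The method

Let $p\ge1$. On $[0,1]$ take the continuous piecewise polynomials of degree $p$ on the mesh $0,2^{-p},\dots,\frac12,1$. Let $\mathcal H_p$ consist of the fields in $H_0^1(\Omega)^d$ whose components lie, on each patch, in the $d$-fold tensor product of this space. Then $\dim\mathcal H_p\le Cp^{2d}$.

Fix $\theta\in(0,1]$. Take the time mesh $0,2^{-p}T,\dots,T/2,T$ and divide each interval into the least number of equal parts of length at most $\theta/p$. This gives steps $I_n=(t_{n-1},t_n]$ of length $k_n$. Their number $n_p$ is at most $p+1+Tp/\theta$. Let $\mathcal Q_n$ be the right Radau quadrature on $I_n$ with $p+1$ nodes. It has positive weights and is exact for degree $2p$.

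We use Temam's penalty and convection forms [Te]:

$$a_\eta(v,\phi)=\nu(\nabla v,\nabla\phi)+\eta^{-1}(\operatorname{div}v,\operatorname{div}\phi),$$

$$c(w,v,\phi)=((w\cdot\nabla)v,\phi),\qquad \tilde c(w,v,\phi)=c(w,v,\phi)+\tfrac12((\operatorname{div}w)v,\phi).$$

For fields in $H^1_0$,

$$\tilde c(w,v,v)=0,\qquad |c(w,v,\phi)|+|\tilde c(w,v,\phi)|\le C|w|_1|v|_1\|\phi\|_{L^3},\qquad \|\phi\|_{L^3}^2\le C\|\phi\|\,|\phi|_1. \tag{3}$$

Put $U(t_0^-)=u_0$. On each step find $U\in\mathbb P_p(I_n;\mathcal H_p)$ such that, for all $v$ in the same space,

$$\int_{I_n}(\partial_tU,v)\,dt+\big(U(t_{n-1}^+)-U(t_{n-1}^-),v(t_{n-1}^+)\big)+\mathcal Q_n\big[a_\eta(U,v)+\tilde c(\bar U,U,v)-(f,v)\big]=0. \tag{4}$$

With $\bar U=U$ this is the Radau IIA method in its discontinuous Galerkin form. We also consider a linear version: put $U^{(0)}=0$, and let $U^{(j)}$ solve (4) on $[0,T]$ with $\bar U=U^{(j-1)}$.

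**Theorem 2.** *Assume (D) and (S). There are $\beta,\theta_0\in(0,1]$ with the following property. For each $\theta\in(0,\theta_0]$ there is $C$ such that, for all $p,j\ge1$ and $e^{-\beta p}\le\eta<1$, the function $U^{(j)}$ is uniquely defined and*

$$\|u-U^{(j)}\|_{L^\infty(0,T;L^2)}+\|u-U^{(j)}\|_{L^2(0,T;H_0^1)}\le Cp^{3/2}\big(\eta^{1/16}+2^{-j}\big).$$

*The nonlinear scheme has a solution, and every solution satisfies this bound without the term $2^{-j}$.*

*In particular, take $\eta=e^{-\beta p}$ and $j=p$. With $N=n_p(p+1)\dim\mathcal H_p$ space-time unknowns, the error is at most*

$$C\exp\big(-bN^{1/(2d+2)}\big),\qquad b>0.$$

Accuracy $\varepsilon$ is thus reached by solving $O(\log^2(1/\varepsilon))$ linear systems, each of size $O(\log^{2d+1}(1/\varepsilon))$.

**Theorem 3.** *Let $f$ be time-independent and analytic on each closed simplex. Let $u\in V$ be any steady weak solution. Then $\zeta\mapsto u\circ\Phi_\zeta\in H^1_0$ is analytic, and*

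$$\inf_{v\in\mathcal H_p}|u-v|_1\le Ce^{-bp}.$$

*Suppose also that $c_*|u|_1<\nu$, where $c_*$ is the norm of $\tilde c$ on $(H_0^1)^3$. Then every solution $U\in\mathcal H_p$ of $a_\eta(U,v)+\tilde c(U,U,v)=(f,v)$, $v\in\mathcal H_p$, satisfies*

$$|u-U|_1\le C\big(\eta^{1/2}+\eta^{-1/2}e^{-bp}\big),\qquad 0<\eta\le1.$$

*Scope.* The error bounds concern the velocity and assume exact spatial integrals and exact arithmetic. They are not uniform as $\nu\to0$, and the exponent of $N$ is not claimed to be optimal. Our weights degenerate on all faces of the triangulation, so for steady plane flow with small data the corner-weighted class of [MS] is sharper.

## 3. Tools

We use three published facts. Here $L_0^2$ denotes the functions of mean zero.

**(F1) Bogovskiĭ operator** [GHH]. On a bounded Lipschitz domain there is a bounded linear map $\mathcal B:L_0^2\to H_0^1(\Omega)^d$ with $\operatorname{div}\mathcal Bq=q$ and $\|\mathcal Bq\|\le C\|q\|_{(H^1(\Omega))'}$.

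**(F2) Stokes regularity** [MW]. On a bounded Lipschitz domain the Dirichlet Stokes problem is well posed in $W_0^{1,r}\times L^r/\mathbb R$ for $r$ near $2$. Fix such an $r\in(2,3]$. Since $L^{3/2}\subset W^{-1,r}$, the solution $(w,q)\in V\times L_0^2$ of $-\nu\Delta w+\nabla q=g$ satisfies $\|w\|_{W^{1,r}}+\|q\|\le C\|g\|_{L^{3/2}}$.

**(F3) Polynomials** (see [CHQZ]). If a function is holomorphic and bounded by $M$ in a fixed complex neighbourhood of $[0,1]^k$, its tensor Gauss–Lobatto interpolant of degree $p$ has $W^{1,\infty}$ error at most $CMe^{-bp}$. For $q\in\mathbb P_p(0,1)$:

- $\|q'\|\le Cp^2\|q\|$, both in $L^2$ and in $L^\infty$;
- $\|q\|_{L^\infty}\le(p+1)\|q\|_{L^2}$;
- the Gauss–Lobatto quadrature of $|q|^2$ lies between $\int|q|^2$ and $3\int|q|^2$.

The statements in (F3) also hold for Hilbert-valued functions.

Let $A$ be the Stokes operator, $\langle Av,\phi\rangle=\nu(\nabla v,\nabla\phi)$, with eigenvalues $\mu_k>0$. Let $V_\sigma$ be the Hilbert scale with norms $\|A^{\sigma/2}v\|$, so that $V_1=V$ and $V_0=H$. Interpolation gives $V_{1/2}\subset[L^2,L^6]_{1/2}=L^3$. Put $B(w,v)=c(w,v,\cdot)$. By (3) and the spectral theorem,

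$$\|B(w,v)\|_{V_{-1/2}}\le C|w|_1|v|_1,\qquad \|e^{-tA}\|_{V_{-1/2}\to V}\le Ct^{-3/4}. \tag{5}$$

The next lemma is classical. We include the argument to show that no smoothness of $\partial\Omega$ is needed.

**Lemma 4.** *Under (D), condition (S) holds if $d=2$, and it holds for small $T_*$ if $d=3$. A strong solution is unique among weak solutions in $L^4(V)$, and*

$$\|u(t)-u_0\|\le Ct^{1/2}. \tag{6}$$

*Proof.* Local existence follows from (5) by contraction in $C([0,T_*];V)$.

For $d=2$ we have $V_{1/2}\subset H^{1/2}(\mathbb R^2)\subset L^4$, so $\|B(v,v)\|_{V_{-1/2}}\le C\|v\|_{V_{1/2}}|v|_1$. Testing the eigenfunction Galerkin equations with $A^{1/2}u$ gives

$$\tfrac d{dt}\|u\|_{V_{1/2}}^2\le C\big(1+|u|_1^2\|u\|_{V_{1/2}}^2\big).$$

The energy inequality bounds $\int|u|_1^2$, so $u$ is bounded in $V_{1/2}$. Duhamel's formula now gives $|u(t)|_1\le C+C\int_0^t(t-t')^{-3/4}|u(t')|_1dt'$. The singular Gronwall lemma and passage to the limit yield (S).

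A weak solution in $L^4(V)$ has time derivative in $L^2(V')$. Its difference $e$ from a strong solution therefore satisfies

$$\tfrac12\tfrac d{dt}\|e\|^2+\nu|e|_1^2=-c(e,u,e)\le\nu|e|_1^2+C\|e\|^2,$$

so $e=0$. Finally, $\partial_tu\in L^\infty(V')$, and (6) follows from $\|v\|^2\le|v|_1\|v\|_{V'}$. ∎

## 4. Proof of Theorem 1

### Step 1. Deforming solenoidal fields

Write $J_\zeta=\det D\Phi_\zeta$ and $\nabla_\zeta w=(\nabla w)(D\Phi_\zeta)^{-1}$, where $\nabla w$ is the Jacobian matrix. The map $\zeta\mapsto D\Phi_\zeta\in L^\infty$ is analytic.

Since $D\Phi_\zeta$ jumps across faces, the Piola transform does not preserve $H^1$. We correct the divergence in another way.

**Lemma 5.** *There are operators $S_\zeta$, with $S_0=I$, that are analytic in $\zeta$ with values in each of $\mathcal L(L^2)$, $\mathcal L(H_0^1)$ and $\mathcal L(V_{1/2},L^3)$, such that for small real $\zeta$*

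$$\Psi_\zeta v=(S_\zeta v)\circ\Phi_{-\zeta}$$

*is an automorphism of $V$ and of $H$.*

*Proof.* Put $N_\zeta=J_\zeta(D\Phi_\zeta)^{-1}-I$ and $D_\zeta w=\operatorname{tr}((\nabla w)N_\zeta)$. For $w=\tilde w\circ\Phi_\zeta\in H_0^1$ the chain rule gives

$$\operatorname{div}w+D_\zeta w=J_\zeta\,(\operatorname{div}\tilde w)\circ\Phi_\zeta. \tag{7}$$

Multiply by $q\in H^1(\Omega)$, change variables, integrate by parts and change back. The result is

$$(D_\zeta w,q)=-(N_\zeta w,\nabla q).$$

Thus $D_\zeta$ is analytic with values in $\mathcal L(H_0^1,L_0^2)$ and in $\mathcal L(L^2,(H^1)')$, and $D_0=0$.

By (F1), $\Theta_\zeta=I+\mathcal BD_\zeta$ is analytic with values in $\mathcal L(H_0^1)$ and, after extension by density, in $\mathcal L(L^2)$. By the Neumann series, so is $S_\zeta=\Theta_\zeta^{-1}$. Interpolating the bounds on the Taylor coefficients of $S_\zeta$, as maps $H\to L^2$ and $V\to L^6$, gives analyticity in $\mathcal L(V_{1/2},L^3)$.

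The left side of (7) equals $\operatorname{div}\Theta_\zeta w$. Hence $\Theta_\zeta w\in V$ if and only if $\tilde w\in V$. So $\Psi_\zeta V=V$, and taking $L^2$ closures gives $\Psi_\zeta H=H$. ∎

Let $\xi=(s,\zeta)$ and $I=(0,T)$. Define $M_\zeta$, $A_\zeta$, $B_\zeta$ and $f_\xi$ by

$$\begin{aligned}
(M_\zeta v,\phi)&=(\Psi_\zeta v,\Psi_\zeta\phi)=\int_\Omega J_\zeta\,S_\zeta v\cdot S_\zeta\phi,\\
\langle A_\zeta v,\phi\rangle&=\nu(\nabla\Psi_\zeta v,\nabla\Psi_\zeta\phi)=\nu\int_\Omega J_\zeta\,\nabla_\zeta S_\zeta v:\nabla_\zeta S_\zeta\phi,\\
\langle B_\zeta(w,v),\phi\rangle&=c(\Psi_\zeta w,\Psi_\zeta v,\Psi_\zeta\phi)=\int_\Omega J_\zeta\,\big((\nabla_\zeta S_\zeta v)S_\zeta w\big)\cdot S_\zeta\phi,\\
(f_\xi(t),\phi)&=(f(e^st),\Psi_\zeta\phi)=\int_\Omega J_\zeta\,f(e^st,\Phi_\zeta x)\cdot S_\zeta\phi .
\end{aligned}$$

The integral expressions show that these objects are analytic with values in $\mathcal L(H)$, in $\mathcal L(V,V')$, in the bounded bilinear maps $V\times V\to V_{-1/2}$, and in $L^2(I;H)$, respectively. By (D), the element

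$$g_\zeta=\Psi_\zeta^{-1}u_0=\Theta_\zeta(u_0\circ\Phi_\zeta)\in V$$

is analytic too.

### Step 2. The fractional space-time setting

We shift the spaces of [PSZ] by a quarter of a time derivative, which accommodates the three-dimensional nonlinearity. Let $X$ and $Y$ be the closed subspaces of elements supported in $t\ge0$ in

$$H^{3/4}(\mathbb R;H)\cap H^{1/4}(\mathbb R;V)\qquad\text{and}\qquad H^{-1/4}(\mathbb R;H)+H^{1/4}(\mathbb R;V'),$$

respectively. Expand in eigenfunctions of $A$, take the Fourier transform in time, and write $\langle\omega\rangle=1+|\omega|$. Up to equivalence, the squared norms of $X$ and $Y$ have the weights

$$\langle\omega\rangle^{1/2}(\langle\omega\rangle+\mu_k)\qquad\text{and}\qquad\langle\omega\rangle^{1/2}(\langle\omega\rangle+\mu_k)^{-1}.$$

The second weight is at most $\mu_k^{-1/2}$. Together with the Sobolev embeddings and $1_I\in H^{1/4}(\mathbb R)$, this gives the continuous inclusions

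$$X\subset L^4(\mathbb R;V)\cap C_b(\mathbb R;H),\qquad L^2(I;V_{-1/2})\subset Y,\qquad 1_I\otimes V'\subset Y. \tag{8}$$

In particular, elements of $X$ vanish at $t=0$.

**Lemma 6.** *Let $\mathcal Kv=1_I\,(B(u,v)+B(v,u))$. Both $\partial_t+A$ and $\partial_t+A+\mathcal K$ are isomorphisms $X\to Y$.*

*Proof.* Since $|i\omega+\mu_k|\simeq\langle\omega\rangle+\mu_k$, the operator $\partial_t+A$ is an isomorphism between the spaces on the whole line. (This is the Fourier form of the Hilbert-transform coercivity used in [PSZ].) If the right side vanishes for $t<0$, each mode of the solution is a square-integrable multiple of $e^{-\mu_kt}$ there, and so vanishes. Hence $E=(\partial_t+A)^{-1}$ maps $Y$ onto $X$.

By (5), (8) and (S), $\mathcal K:L^4(I;V)\to Y$ is bounded, and for $t\in I$

$$|E\mathcal Kv(t)|_1\le C\int_0^t(t-t')^{-3/4}|v(t')|_1\,dt'.$$

The $n$th power of $E\mathcal K$ on $L^4(I;V)$ thus has norm at most $C^n/\Gamma(1+n/4)$. For $g\in Y$ the equation $v+E\mathcal Kv=Eg$ therefore has a unique solution in $L^4(I;V)$. Then $E(g-\mathcal Kv)$ is the unique solution in $X$. ∎

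### Step 3. The implicit function theorem

Define

$$\mathcal F(\xi,v)=e^{-s}M_\zeta\partial_tv+A_\zeta v+1_I\big[A_\zeta g_\zeta+B_\zeta(g_\zeta+v,g_\zeta+v)-f_\xi\big].$$

For $v\in X$, the first term lies in $H^{-1/4}(\mathbb R;H)$ and the second in $H^{1/4}(\mathbb R;V')$. The remaining terms lie in $Y$ by (8). So $\mathcal F(\xi,\cdot):X\to Y$ is a bounded quadratic polynomial whose coefficients are analytic in $\xi$.

Let $v_*=E\,1_I(f_0-Au_0-B(u,u))\in X$, where $f_0$ is $f_\xi$ at $\xi=0$. By Duhamel's formula, $v_*=u-u_0$ on $I$. Hence

$$\mathcal F(0,v_*)=0,\qquad D_v\mathcal F(0,v_*)=\partial_t+A+\mathcal K.$$

By Lemma 6 and the analytic implicit function theorem, there is an analytic map $\xi\mapsto v_\xi\in X$ with $\mathcal F(\xi,v_\xi)=0$.

For small real $\xi$, define $\tilde u(e^st)=u_0+\Psi_\zeta v_\xi(t)$ for $t\in I$. Since $\Psi_\zeta V=V$, the equation $\mathcal F=0$ says that $\tilde u\in L^4(0,e^sT;V)$ is a weak solution of (1). By Lemma 4, $\tilde u=u$. Therefore

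$$G(\xi)(t):=u(e^st)\circ\Phi_\zeta=S_\zeta\big(g_\zeta+v_\xi(t)\big)$$

is analytic in $\xi$ with values in $L^4(I;H_0^1)$.

### Step 4. Evaluation at a fixed time

Choose a polydisc on which $G$ and $\partial_sG$ are holomorphic and bounded. For real $\xi$ we have $t\partial_tG=\partial_sG$ as distributions on $I$. By the identity theorem this holds on the whole polydisc. The Sobolev inequality on $(t/2,t)$ gives

$$|G(\xi)(t)|_1\le Ct^{-1/4}\big(\|G(\xi)\|_{L^4(I;H^1_0)}+\|t\partial_tG(\xi)\|_{L^4(I;H^1_0)}\big)\le Ct^{-1/4}.$$

Evaluation at $t$ is bounded for the norm in parentheses, so $\xi\mapsto G(\xi)(t)$ is holomorphic. The derivative bounds follow from (2) and Cauchy's estimates. ∎

## 5. Exponential approximation in space

**Proposition 7.** *Let $r>2$ and $g\in H_0^1(\Omega)^d$ with $\|g\|_{W^{1,r}}\le M$. Suppose that $\zeta\mapsto g\circ\Phi_\zeta\in H_0^1$ is holomorphic and bounded by $M$ on the polydisc of radius $\rho$. Then*

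$$\inf_{v\in\mathcal H_p}|g-v|_1\le CMe^{-bp},$$

*where $C,b>0$ depend only on $r$, $\rho$ and the geometry.*

*Proof.* We work in patch coordinates and write $\mathbf y=y_1\cdots y_d$.

*(a) Pointwise bounds.* Let $\psi$ be $g$ or one of its first $y$-derivatives. By (2), the map $z\mapsto\psi(e^{z_1}y_1,\dots,e^{z_d}y_d)\in L^2((0,1)^d)$ is holomorphic and bounded by $CM$ for $|z_i|<\rho$. Cauchy's estimates give

$$\|(y\partial_y)^\alpha\psi\|_{L^2((0,1)^d)}\le CM\alpha!\,\rho^{-|\alpha|}.$$

In the variables $\log y_i$, the box $\prod_i(y_i/2,y_i)$ is a cube of fixed size, and its volume element is comparable to $\mathbf y^{-1}dy$. The embedding $H^2\subset L^\infty$ on this cube yields

$$|(y\partial_y)^\alpha\psi(y)|\le CM\alpha!\,(2/\rho)^{|\alpha|}\,\mathbf y^{-1/2},\qquad y\in(0,1]^d. \tag{9}$$

On the same cube, the $H^2$ norm of $\psi$ is at most $CM\mathbf y^{-1/2}$. Its $L^2$ norm is at most $CM\mathbf y^{-1/r}$, by Hölder's inequality. Agmon's inequality $\|\psi\|_{L^\infty}\le C\|\psi\|_{L^2}^{1/4}\|\psi\|_{H^2}^{3/4}$, valid for $d\le3$, gives

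$$|g(y)|+|\nabla_yg(y)|\le CM\,\mathbf y^{-\gamma},\qquad \gamma=\frac1{4r}+\frac38<\frac12. \tag{10}$$

*(b) Truncation.* Let $h=2^{-m}$, with $1\le m\le p$ to be chosen. On each patch put

$$g^h(y)=g(\max(y_1,h),\dots,\max(y_d,h)).$$

This function also satisfies (10), and it equals $g$ where all $y_i\ge h$. Hence

$$\|g-g^h\|_{H^1(Q)}\le CMh^{1/2-\gamma}. \tag{11}$$

Write $[\,\cdot\,]_\Gamma$ for the jump across a patch face $\Gamma$, or for the trace if $\Gamma\subset\partial\Omega$. On faces $\{y_i=1\}$ we have $[g^h]_\Gamma=0$.

Consider a face $\{y_1=0\}$; the other indices are treated in the same way. Integrating (10) in $y_1$ shows that the trace $g(0,y')$ is continuous for $y'\in(0,1]^{d-1}$, and that

$$|g(h,y')-g(0,y')|\le CMh^{1-\gamma}(y_2\cdots y_d)^{-\gamma}.$$

The traces of $g$ agree across interior faces and vanish on $\partial\Omega$. Therefore

$$\|[g^h]_\Gamma\|_{L^2(\Gamma)}\le CMh^{1-\gamma}. \tag{12}$$

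*(c) Interpolation.* On each patch let $w$ be the piecewise tensor Gauss–Lobatto interpolant of $g^h$, of degree $p$, on the mesh $0,h,2h,4h,\dots,1$. The mesh defining $\mathcal H_p$ refines this one.

On each box, $g^h$ is constant in the variables that range over $[0,h]$. In the other variables, (9) shows that it extends holomorphically to a fixed neighbourhood of the rescaled box, with bound $CMh^{-d/2}$. By (F3), for some $b_0>0$,

$$\|g^h-w\|_{L^\infty(Q)}+h\|\nabla(g^h-w)\|_{L^\infty(Q)}\le CMh^{-d/2}e^{-b_0p}. \tag{13}$$

The function $w$ is continuous on each patch and has no jump across faces $\{y_i=1\}$.

*(d) Removing the jumps.* We use a nodal correction in the spirit of [BE]. By (G), an interpolation node of one patch is a node of every patch containing it. At a node $x\in\partial\Omega$ put $v(x)=0$. At any other node let $v(x)$ be the value of $w$ from one chosen patch containing $x$. These nodal values define a function $v\in\mathcal H_p$.

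Any two patches containing $x$ are joined by a chain of patches sharing faces that contain $x$. Indeed, since $\Omega$ is Lipschitz, $x$ has arbitrarily small neighbourhoods whose intersection with $\Omega$ is connected, and removing the skeleton of codimension two keeps it connected. If $x\in\partial\Omega$, some boundary face contains $x$. Consequently

$$|w|_Q(x)-v(x)|\le\sum_{\Gamma\ni x}|[w]_\Gamma(x)|,$$

and only faces of type $\{y_i=0\}$ contribute.

By (G), the weight of $x$ in the composite tensor Gauss–Lobatto rule is the same in all patches containing $x$. For a contributing face $\Gamma$, this weight equals the weight of $x$ in $\Gamma$ times the one-dimensional weight of the node $0$. The last factor is at most $h$. Square the inequality above, sum with these weights and use the norm equivalence in (F3):

$$\sum_Q\|w-v\|_{L^2(Q)}^2\le Ch\sum_\Gamma\|[w]_\Gamma\|_{L^2(\Gamma)}^2 .$$

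All mesh intervals have length at least $h$. The inverse inequality, (12) and (13) therefore give

$$\|w-v\|_{H^1(Q)}\le CMp^2h^{-1/2}\big(h^{1-\gamma}+h^{-d/2}e^{-b_0p}\big).$$

Combining this with (11) and (13),

$$|g-v|_1\le CMp^2\big(h^{1/2-\gamma}+h^{-3}e^{-b_0p}\big).$$

Take $m=\lceil\kappa p\rceil$, where $0<\kappa\le1$ and $3\kappa\log2<b_0$. ∎

Let $P$ be the orthogonal projection of $H_0^1$ onto $\mathcal H_p$. Theorem 1 gives $|\partial_tu(t)|_1\le Ct^{-5/4}$. By (S), $(u\cdot\nabla)u$ is bounded in $L^{3/2}$. Apply (F2) with right side $f-\partial_tu-(u\cdot\nabla)u$, and then Proposition 7. For $0<t\le T$ we obtain

$$\|\pi(t)\|\le Ct^{-5/4},\qquad |u(t)-Pu(t)|_1\le Ct^{-5/4}e^{-bp}. \tag{14}$$

## 6. Proof of Theorem 2

Write $\|v\|_\eta^2=a_\eta(v,v)$, and let $\|\cdot\|_*$ be the dual norm on $\mathcal H_p$.

Testing (4) with $U$ and using (3) bounds $U$ on $I_n$ in terms of $U(t_{n-1}^-)$ and $f$, independently of $\bar U$. So the linear problem is uniquely solvable. Its solution depends continuously on $\bar U$, and Brouwer's theorem gives a solution with $\bar U=U$.

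### Step 1. A comparison function

Let $\tau=2^{-m}T$ with $1\le m\le p$. This is a mesh point. The steps in $[\tau,T]$ satisfy

$$\min(\tau,\theta/(2p))\le k_n\le t_{n-1}.$$

On these steps let $u_p$ be the Gauss–Lobatto interpolant of $u$ in time, of degree $p$. Since $k_n\le t_{n-1}$, Theorem 1 shows that $u$ is holomorphic in a fixed neighbourhood of each rescaled step. By (F3),

$$|u-u_p|_1+k_n|\partial_t(u-u_p)|_1\le C\tau^{-1/4}e^{-bp}\quad\text{on }I_n.$$

Define $W=Pu_p$ on $[\tau,T]$ and $W=W(\tau)$ on $[0,\tau]$. This function is continuous in time and belongs to the discrete space. By (14),

$$|u-W|_1+|u_p-W|_1\le C\tau^{-5/4}e^{-bp}\quad\text{on }[\tau,T], \tag{15}$$

with $C$ and $b$ independent of $\theta$. Put $\beta=\min(1,b/2)$. Markov's inequality for the polynomial $u_p-W$ gives

$$|u-W|_1+|\partial_t(u-W)|_1\le C\tau^{-3}e^{-\beta p}\quad\text{on }[\tau,T],$$

where now $C$ may depend on $\theta$.

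Given $e^{-\beta p}\le\eta<1$, choose $m=\lceil\frac18\log_2(1/\eta)\rceil$. Then $1\le m\le p$ and $\tau\simeq\eta^{1/8}$. Hence

$$|u-W|_1+|\partial_t(u-W)|_1\le C\eta^{5/8}\quad\text{on }[\tau,T]. \tag{16}$$

Since $\operatorname{div}u=0$, it follows that $\|W\|_\eta\le C$ on $[0,T]$. By (15), $|W|_1\le\Lambda$ with $\Lambda$ independent of $p$, $\eta$ and $\theta$. Using (6) on $[0,\tau]$, we also get

$$\|u-W\|_{C([0,T];L^2)}+\|u-W\|_{L^2(0,T;H_0^1)}\le C\eta^{1/16}. \tag{17}$$

### Step 2. The residual

Define

$$\langle R,v\rangle=(\partial_tW,v)+a_\eta(W,v)+\tilde c(W,W,v)-(f,v).$$

On the steps in $[0,\tau]$ we have $\partial_tW=0$, so $\|R\|_*\le C$. On the other steps, equation (1) gives

$$\langle R,v\rangle=(\partial_t(W-u),v)+a_\eta(W-u,v)+\tilde c(W,W,v)-\tilde c(u,u,v)+(\pi,\operatorname{div}v).$$

There, by (14) and (16),

$$\|R\|_*\le C\big(\eta^{-1/2}\eta^{5/8}+\eta^{1/2}\tau^{-5/4}\big)\le C\eta^{1/8}.$$

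Together with (17), this yields

$$\mathcal R:=\|u_0-W(0)\|^2+3\sum_n\mathcal Q_n\big[\|R\|_*^2\big]\le C\eta^{1/8}. \tag{18}$$

### Step 3. Coercivity with explicit dependence on the degree

We need a test function that controls the $L^2$ norm in time and preserves the cancellation in (3).

**Lemma 8.** *Let $\delta=1/(4p+2)$, $e\in\mathbb P_p([0,1];L^2)$ and $e^-\in L^2$. Let $v\in\mathbb P_p$ interpolate $(1-\delta\sigma)e(\sigma)$ at the right Radau nodes. Then*

$$\int_0^1(e',v)\,d\sigma+(e(0)-e^-,v(0))\ge\frac{1-\delta}2\|e(1)\|^2-\frac12\|e^-\|^2+\frac\delta4\int_0^1\|e\|^2d\sigma.$$

*Proof.* Put $\mathsf m^2=\int_0^1\|e\|^2$. The quadrature is exact for degree $2p$, so

$$\int_0^1(e',v)=\int_0^1(1-\delta\sigma)(e',e)=\frac{1-\delta}2\|e(1)\|^2-\frac12\|e(0)\|^2+\frac\delta2\mathsf m^2 .$$

Let $L_k$ be the Legendre polynomials on $[0,1]$ with $L_k(1)=1$. Let $\hat e$ be the coefficient of $L_p$ in $e$, so that $\|\hat e\|^2\le(2p+1)\mathsf m^2$. The Radau nodes are the zeros of $L_{p+1}-L_p$. Comparing leading coefficients,

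$$v=(1-\delta\sigma)e+\delta\,\frac{p+1}{4p+2}\,(L_{p+1}-L_p)\,\hat e .$$

Hence $\|v(0)-e(0)\|^2\le\delta^2(2p+1)\mathsf m^2=\delta\mathsf m^2/2$. With $z=e(0)-e^-$,

$$(z,v(0))=\tfrac12\|e(0)\|^2-\tfrac12\|e^-\|^2+\tfrac12\|z\|^2+(z,v(0)-e(0))\ge\tfrac12\|e(0)\|^2-\tfrac12\|e^-\|^2-\tfrac\delta4\mathsf m^2.$$

Add this to the first identity. ∎

### Step 4. The error

Put $e=U-W$, $\bar e=\bar U-W$, $e_n=e(t_n^-)$ and $e_0=u_0-W(0)$. We have

$$\tilde c(\bar U,U,v)-\tilde c(W,W,v)=\tilde c(\bar U,e,v)+\tilde c(\bar e,W,v).$$

Since $W$ is continuous and $\mathcal Q_n$ integrates $(\partial_tW,v)$ exactly, (4) becomes

$$\int_{I_n}(\partial_te,v)+(e(t_{n-1}^+)-e_{n-1},v(t_{n-1}^+))+\mathcal Q_n\big[a_\eta(e,v)+\tilde c(\bar U,e,v)\big]=-\mathcal Q_n\big[\tilde c(\bar e,W,v)+\langle R,v\rangle\big].$$

Take $v$ from Lemma 8, rescaled to $I_n$. At each quadrature node, $v$ equals $e$ times a number in $[\frac56,1]$. By (3) and Young's inequality, at each node

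$$\tilde c(\bar U,e,v)=0,\qquad a_\eta(e,v)\ge\tfrac56\|e\|_\eta^2,\qquad |\langle R,v\rangle|\le\tfrac16\|e\|_\eta^2+\tfrac32\|R\|_*^2,$$

$$|\tilde c(\bar e,W,v)|\le\tfrac18\|\bar e\|_\eta^2+\tfrac16\|e\|_\eta^2+C_0\|e\|^2 .$$

Here $C_0$ depends only on $\Omega$, $\nu$ and $\Lambda$.

Put $\theta_0=\min(1,1/(48C_0))$. Since $\delta\ge1/(6p)$, we have $C_0k_n\le\delta/8$ whenever $\theta\le\theta_0$. With $\mathsf m_n^2=k_n^{-1}\int_{I_n}\|e\|^2$, we obtain

$$(1-\delta)\|e_n\|^2-\|e_{n-1}\|^2+\frac\delta4\mathsf m_n^2+\int_{I_n}\|e\|_\eta^2\le\frac14\int_{I_n}\|\bar e\|_\eta^2+3\mathcal Q_n\big[\|R\|_*^2\big].$$

Multiply by $\omega_n=(1-\delta)^{n-1}$ and sum over $n$. The first two terms telescope. Writing $\mathcal E(e)=\sum_n\omega_n\int_{I_n}\|e\|_\eta^2$, we get

$$\frac\delta4\sum_n\omega_n\mathsf m_n^2+\mathcal E(e)\le\frac14\mathcal E(\bar e)+\mathcal R. \tag{19}$$

Because $n_p\le Cp$, the weights $\omega_n$ are bounded below independently of $p$.

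For the nonlinear scheme $\bar e=e$, so $\mathcal E(e)\le\frac43\mathcal R$. For the linear version, $\mathcal E(U^{(0)}-W)=\mathcal E(W)\le C$, and induction gives

$$\mathcal E(U^{(j)}-W)\le C4^{-j}+\tfrac43\mathcal R.$$

Returning to (19) and using (F3),

$$\sup_{I_n}\|e\|^2\le(p+1)^2\mathsf m_n^2\le Cp^3(4^{-j}+\mathcal R),$$

where $4^{-j}$ is absent in the nonlinear case. With (17) and (18), this proves the error bound.

For $\eta=e^{-\beta p}$ and $j=p$ the bound is at most $Ce^{-\beta p/17}$. Since $N\le Cp^{2d+2}$, the theorem follows. ∎

## 7. Proof of Theorem 3

The linearization at a large steady solution may be singular. We remove this obstacle by adding a term of finite rank that vanishes at $u$.

By (3) there is $\kappa>0$ such that $|c(e,u,e)|\le\frac\nu2|e|_1^2+\kappa\|e\|^2$ for $e\in V$. Let $\Pi$ be the $L^2(\Omega)$ projection onto polynomial fields of degree at most $\ell$. Since $V\subset L^2$ is compact, we can fix $\ell$ so large that $\kappa\|e-\Pi e\|^2\le\frac\nu4|e|_1^2$ on $V$. Then

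$$\nu|e|_1^2+c(e,u,e)+\kappa\|\Pi e\|^2\ge\tfrac\nu4|e|_1^2,\qquad e\in V. \tag{20}$$

With the notation of Section 4, define $\mathcal G(\zeta,v)\in V'$ by

$$\langle\mathcal G(\zeta,v),\phi\rangle=\langle A_\zeta v+B_\zeta(v,v)-f_\zeta,\phi\rangle+\kappa\big(\Pi(\Psi_\zeta v-u),\Psi_\zeta\phi\big).$$

For a polynomial field $q$, the functional $v\mapsto(\Psi_\zeta v,q)=\int J_\zeta S_\zeta v\cdot(q\circ\Phi_\zeta)$ is analytic in $\zeta$. So $\mathcal G$ is analytic. We have $\mathcal G(0,u)=0$, and $D_v\mathcal G(0,u)$ is coercive by (20). The implicit function theorem gives an analytic family $v_\zeta\in V$ with $\mathcal G(\zeta,v_\zeta)=0$.

For real $\zeta$ put $e=\Psi_\zeta v_\zeta-u$. Test with $\phi=\Psi_\zeta^{-1}e$ and subtract the equation for $u$. This shows that the left side of (20) vanishes, so $e=0$. Thus $u\circ\Phi_\zeta=S_\zeta v_\zeta$ is analytic. By (F2), $u\in W^{1,r}$, and Proposition 7 gives the approximation bound.

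For the last assertion take $W=Pu$, so that $|W|_1\le|u|_1$. As in Step 2 of Section 6, its residual satisfies $\|R\|_*\le C(\eta^{1/2}+\eta^{-1/2}e^{-bp})$. The error $e=U-W$ obeys

$$\|e\|_\eta^2=-\tilde c(e,W,e)-\langle R,e\rangle\le\frac{c_*|u|_1}{\nu}\|e\|_\eta^2+\|R\|_*\|e\|_\eta .$$

The first term on the right can be absorbed, which proves the claim. ∎
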